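\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Grd}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\sour}{\mathsf{s}}
\newcommand{\tar}{\mathsf{t}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SP}[1]{\langle #1\rangle}
\newcommand{\rmap}{\longrightarrow}
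\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title[]{Proper presymplectic groupoids and root orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify proper twisted presymplectic groupoids up to Morita
equivalence, with no regularity assumption, by a root orbifold and a
cohomology class of degree two. We also show that every twisted
presymplectic groupoid is Morita equivalent to the
source-simply-connected groupoid of a Poisson manifold. The same
invariants therefore classify Poisson manifolds of strong proper type.
\end{abstract}

\tableofcontents

\section{Introduction}

The aim of this paper is to classify, up to Morita equivalence, the
proper Lie groupoids that integrate twisted Dirac structures. Each
such groupoid is the target of a theory of moment maps, which depends
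only on its Morita class \cite{xu}. The coadjoint action of a compact
group gives the usual theory, and the conjugation action gives the
group-valued moment maps of \cite{AMM}. The classification lists all
theories of this kind. It also covers the Poisson counterparts of
compact Lie groups studied by Crainic, Fernandes and Mart\'inez Torres
\cite{CFM1,CFM2,CFM3}.

Consider a Lie groupoid $\Grd$ over $M$ with $\dim\Grd=2\dim M$, and a
closed 3-form $\phi$ on $M$. A 2-form $\omega$ makes $\Grd$ a
\textit{twisted presymplectic groupoid} if
$$
m^*\omega=p_1^*\omega+p_2^*\omega,\qquad
\dd\omega=\sour^*\phi-\tar^*\phi,
$$
and $\ker\omega\cap\ker T\sour\cap\ker T\tar=0$ along $M$. When $\Grd$
is $\sour$-simply-connected, these forms correspond to identifications
of its Lie algebroid with a $\phi$-twisted Dirac structure
\cite{bcwz}; a proof by means of linear 2-forms is given in
\cite{BCO}. This describes the forms on a given groupoid, but does not
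say which groupoids occur.

For proper groupoids, the local answer is Zung's linearization theorem
\cite{zung}. The global answer is known in the \textit{regular} case,
where all orbits have the same dimension. The orbit space is then an
integral affine orbifold, and the groupoid defines a symplectic gerbe
over it, classified by a Lagrangian Dixmier--Douady class \cite{CFM2}.
The coadjoint and conjugation groupoids of a nonabelian group are not
regular. For the general case, \cite{CFM3} constructs a resolution and
a Weyl group, and asks for gerbes and Dixmier--Douady classes as part
of its Open Problem~6.

Our first invariant is a \textit{root orbifold} $\fB$: an integral
affine orbifold with corners, whose walls are labelled by roots and
coroots forming a based root datum at each point. It carries a sheaf
$\cZ$ of abelian groups, and the second invariant is a class
$c\in H^2(\fB,\cZ)$. Our main result, Theorem~\ref{thm:main}, is a
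bijection
$$
\frac{\{\text{proper twisted presymplectic groupoids}\}}
{\text{Morita equivalence}}
\;\longleftrightarrow\;
\frac{\{\text{pairs }(\fB,c)\}}{\text{isomorphism}}.
$$
The group containing $c$ is computed by an exact sequence
$$
H^2(\fB,\cA)\to H^2(\partial\fB,\Z)\to H^2(\fB,\cZ)\to
H^3(\fB,\cA)\to H^3(\partial\fB,\Z),
$$
where $\cA$ is the local system of integral affine functions and
$\partial\fB$ is the disjoint union of the walls. Over a point with
finite isotropy group, and more generally without walls, we recover
the regular theory.

Our second result, Theorem~\ref{thm:poisson}, does not need
properness: \textit{every twisted presymplectic groupoid is Morita
equivalent to the $\sour$-simply-connected symplectic groupoid
$\Sigma(M)$ of a Poisson manifold}. Consequently the pairs $(\fB,c)$
also classify the Poisson manifolds of \textit{strong proper type},
those for which $\Sigma(M)$ is proper, up to Morita equivalence in the
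sense of \cite{xu91}. As applications, we describe Picard groups, find
the obstruction to multiplicity-free realizations of a given local
type, and show that every Kac--Moody Weyl group is the Weyl group of
such a Poisson manifold. We do not decide which pairs have compact or
$\sour$-proper representatives.

Several ideas come from earlier work. The sheaf $\cZ$, and the use of
gerbes to glue local Hamiltonian models, are adapted from Knop's
classification of multiplicity-free manifolds \cite{knop}; an
algebraic analogue appears in \cite{DG}. Rigidifying by pinnings is
the classical method of Chevalley and Demazure, and the Picard group
of the basic local model was computed in \cite{BF}. What we add is a
notion of pinned Lagrangian section, called a frame, which turns
Morita equivalences into $\cZ$-torsors compatibly with composition.
Theorem~\ref{thm:poisson} is proved by attaching handles in families,
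in the spirit of Gromov's construction of symplectic forms on open
manifolds \cite{gromov}.

Section~\ref{sec:prelim} collects the background and defines root
orbifolds. Section~\ref{sec:frames} introduces frames, and
Section~\ref{sec:class} uses them to prove the classification.
Section~\ref{sec:poisson} constructs the Poisson manifolds and draws
the consequences.

\subsection{Notations and conventions}
Manifolds and Lie groupoids are Hausdorff and second countable. We
allow components of different, bounded, dimensions; the arrows of a
twisted presymplectic groupoid from a component $M_i$ to a component
$M_j$ then have dimension $\dim M_i+\dim M_j$. The product $gh$ is
defined when $\sour(g)=\tar(h)$. Groupoids and orbifolds to be
classified have connected orbit spaces. A dot denotes the coadjoint
action, and pullbacks by obvious projections are omitted.

\section{Morita equivalence and root data}\label{sec:prelim}

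\subsection{Hamiltonian spaces and Morita equivalence}
\label{subsec:morita}

Let $(\Grd,\omega)$ be a symplectic groupoid over $U$. A
\textbf{Hamiltonian $\Grd$-space} is a symplectic manifold
$(S,\Omega)$ with an action $a:\Grd\times_US\to S$, along a map
$\mu:S\to U$, such that
\begin{equation}\label{eq:ham}
a^*\Omega=\omega+\Omega.
\end{equation}
It is \textbf{principal} if $S\to S/\Grd$ is a principal bundle over a
manifold, in which case $\mu$ is a submersion. A \textbf{Morita
equivalence} is a symplectic manifold with commuting left and right
principal Hamiltonian actions, each moment map being the quotient map
of the other action. The composite $P'\otimes P$ of two equivalences
is a quotient of their fibre product, to which its form pulls back as
$\Omega'+\Omega$. The self-equivalences of $\Grd$, up to isomorphism,
form the group $\Pic(\Grd)$. We need three standard facts; see
\cite{xu91,xu} and \cite[Appendix~A]{CFM2}.

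\begin{itemize}
\item[(M1)] If $S$ is principal and $\mu$ is onto, then
$(S\times_US)/\Grd$ is a symplectic groupoid over $S/\Grd$, Morita
equivalent to $\Grd$. Its source fibres are the fibres of $\mu$.
\item[(M2)] An equivalence $P$ between groupoids $\Grd_1$ and $\Grd_2$
over $U_1$ and $U_2$ amounts to a symplectic groupoid
$\Grd_1\sqcup P\sqcup P^{-1}\sqcup\Grd_2$ over $U_1\sqcup U_2$ in
which every orbit meets both $U_i$. This is its \textit{linking
groupoid}.
\item[(M3)] Morita equivalence extends to twisted presymplectic
groupoids and preserves properness. Pulling back along a map that is
transverse to the orbits and meets all of them gives an equivalent
groupoid. So does a gauge transformation
$(\omega,\phi)\mapsto(\omega+\sour^*\beta-\tar^*\beta,\phi+\dd\beta)$.
\end{itemize}

\begin{lemma}\label{lem:slices}
Every twisted presymplectic groupoid is Morita equivalent to a
symplectic groupoid over a countable disjoint union of balls, whose
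dimensions are bounded and of the same parity.
\end{lemma}

\begin{proof}
Take a small ball $N_x$ through $x$, complementary to the orbit. The
Dirac structure induced on it equals $T_x^*N_x$ at $x$, and gauge
transformations do not change this. After gauging away $\phi$ and
shrinking $N_x$, the structure is therefore Poisson, so the restricted
groupoid is symplectic. Countably many $N_x$ meet all orbits, and
(M3) applies. Finally, $\dim N_x$ is the corank of the Dirac structure
at $x$, whose parity is locally constant and constant along orbits.
\end{proof}

For a Lie group $G$, the action groupoid $G\ltimes\mathfrak{g}^*$ is
symplectic, with form $\dd\SP{\xi,g^{-1}\dd g}$.

\begin{theorem}[\cite{zung}; see also {\cite[Sec.~8]{CFM1}}]
\label{thm:zung}
If the groupoid is proper, with isotropy group $G$ at $x$, then $N_x$
can be chosen so that the restricted symplectic groupoid is isomorphic
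to the restriction of $G\ltimes\mathfrak{g}^*$ to an invariant ball
around $0$.
\end{theorem}

\subsection{Pinned groups and slices}

A \textbf{pinning} of a compact connected Lie group $K$ consists of a
maximal torus $T$, a closed Weyl chamber $\ft^*_+\subset\ft^*$, and a
ray in the real root plane of each simple root. The group $K/Z(K)$
acts simply transitively on pinnings. Every based root datum comes
from a pinned group, and every isomorphism of based root data comes
from a unique isomorphism of pinned groups \cite[\S4]{bourbaki}. We
put $\Lambda=\ker(\exp:\ft\to T)$ and normalize roots to be integral
on $\Lambda$. For $O\subset\ft^*_+$ open, the symplectic groupoid
$\cK_O=K\ltimes(K\cdot O)$ has orbit space $O$.

The stabilizer $L_x$ of $x\in\ft^*_+$ is connected. Its simple roots
are the simple roots $\alpha$ of $K$ with $\SP{x,\alpha^\vee}=0$, so
it inherits a pinning. Let $W_x$ be its Weyl group, and identify
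$\fl_x^*$ with the subspace of $\fk^*$ fixed by the connected centre
of $L_x$. A \textbf{slice} at $x$ is a small convex $L_x$-invariant
open neighbourhood $Y$ of $x$ in $\fl_x^*$. Slices have the following
properties; the last is the cross-section theorem \cite{GS}.
\begin{itemize}
\item[(S1)] The map $K\times_{L_x}Y\to\fk^*$ is an open embedding.
\item[(S2)] Each $L_x$-orbit in $Y$ meets $\ft^*_+$ exactly once. For
$y\in Y\cap\ft^*_+$, we have $L_y\subset L_x$, and small slices at $y$
lie in $Y$.
\item[(S3)] In a Hamiltonian $K$-manifold, the preimage of $Y$ under
the moment map is a symplectic submanifold and a Hamiltonian
$L_x$-manifold.
\end{itemize}

\subsection{Root orbifolds}

Let $K$ and $K'$ be pinned groups, and let $O\subset\ft^*_+$ be open.
We call $\psi:O\to\ft'^*_+$ a \textbf{root map} if, near each $x$, it
is an affine map whose linear part identifies the based root data of
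$L_x$ and $L'_{\psi(x)}$. Root maps are local homeomorphisms. The
identification at $x$ determines a pinned isomorphism
$$
\psi_x:L_x\rmap L'_{\psi(x)},
$$
which restricts to $\psi_y$ for $y$ near $x$. The germ of $\psi$ at
$x$ extends to the $\psi_x$-equivariant affine map
$y\mapsto\psi(x)+(\psi_x)_*(y-x)$ on $\fl_x^*$, which we also denote
by $\psi$.

Let $C=\bigsqcup C_i$ be a countable union of open subsets of the
chambers of pinned groups $K_i$. A \textbf{root orbifold} $\fB$ is
presented by a Hausdorff, second countable, proper \'etale groupoid
$\cE$ over such a space $C$, whose local bisections act by root maps.
An \textbf{isomorphism} of root orbifolds is a Morita equivalence
whose linking groupoid is again of this kind. We call $\fB$
\textit{effective} if only units act by identity germs. Sheaves on
$\fB$ are $\cE$-equivariant sheaves on $C$, and $H^\bullet(\fB,-)$ is
their cohomology.

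In each chart, let $\cZ$ be the sheaf of maps $\zeta$ with values in
$T$ that have, near every point $x$, the form
\begin{equation}\label{eq:Z}
\zeta=z\exp(\dd f),\qquad z\in Z(L_x),\quad
f\in C^\infty(\ft^*)^{W_x}.
\end{equation}
Root maps preserve this condition, so $\cZ$ is a sheaf of abelian
groups on $\fB$. Away from the walls, it is the sheaf of Lagrangian
sections of $T^*C/\Lambda$.

\section{Frames and Morita equivalences}\label{sec:frames}

\subsection{Central bisections}

We first identify $\cZ$ with a sheaf of Lagrangian bisections of the
local model (cf.\ \cite{knop}).

\begin{lemma}\label{lem:central}
Let $Y$ be a slice at $x$ and $L=L_x$. Restriction to $\ft^*_+$ is a
bijection from the germs at $x$ of smooth maps $\zeta:Y\to L$ with
$$
\zeta(l\cdot y)=l\zeta(y)l^{-1},\qquad
\dd\SP{y,\zeta^{-1}\dd\zeta}=0,
$$
onto the stalk $\cZ_x$. Any such map satisfies $\zeta(y)\cdot y=y$.
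\end{lemma}

\begin{proof}
Suppose that $\zeta$ is equivariant. Then $z=\zeta(x)$ is central, and
$\zeta=z\exp\eta$ near $x$, with $\eta:Y\to\fl$ equivariant and
$\eta(x)=0$. The vector $\eta(y)$ is fixed by the stabilizer of $y$.
This stabilizer contains a maximal torus, so $\eta(y)$ belongs to its
Lie algebra, and $\exp(t\eta(y))$ fixes $y$ for all $t$. Hence
$$
\SP{y,\zeta^{-1}\dd\zeta}
=\int_0^1\SP{y,\mathrm{Ad}_{\exp(-t\eta)}\dd\eta}\,\dd t
=\SP{y,\dd\eta}.
$$
This form is closed exactly when $\eta$ is closed as a 1-form on $Y$,
that is, when $\eta=\dd f$ for an $L$-invariant function $f$.
Conversely, any central $z$ and invariant $f$ give a solution.
Restriction identifies $C^\infty(\fl^*)^L$ with
$C^\infty(\ft^*)^{W_x}$ \cite{dadok}, so the solutions restrict to
exactly the germs \eqref{eq:Z}. Injectivity follows from (S2).
\end{proof}

\subsection{Frames}

Let $K'$ and $K$ be pinned groups. A \textbf{$(K',K)$-space} is a
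symplectic manifold $(P,\Omega)$ of dimension $\dim K'+\dim K$, with
commuting free Hamiltonian actions of $K'$ on the left and $K$ on the
right. We normalize the moment maps $\tar:P\to\fk'^*$ and
$\sour:P\to\fk^*$ so that
$$
\tar(k'pk)=k'\cdot\tar(p),\qquad\sour(k'pk)=k^{-1}\cdot\sour(p),
$$
and so that the pullback of $\Omega$ by $(k',p,k)\mapsto k'pk$ is
\begin{equation}\label{eq:pull}
\Omega+\dd\SP{\tar,k'^{-1}\dd k'}+\dd\SP{\sour,\dd k\,k^{-1}}.
\end{equation}
Morita equivalences between groupoids $\cK'_{O'}$ and $\cK_O$ are
examples.

A \textbf{frame} of $P$ over an open set $O\subset\ft^*_+$ is a map
$p:O\to P$ such that $\psi=\tar\circ p$ is a root map and such that,
near each $x\in O$, it extends to a smooth map on a slice at $x$ with
\begin{equation}\label{eq:frame}
\sour\circ p=\id,\quad\tar\circ p=\psi,\quad
p(l\cdot y)=\psi_x(l)\,p(y)\,l^{-1},\quad p^*\Omega=0.
\end{equation}
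By (S2), the extension is unique, and it restricts to the required
extensions at nearby points.

Every germ of a root map comes from a frame. Given $\psi$ and a small
slice $Y$ at $x$, put $L=L_x$, $L'=L'_{\psi(x)}$ and $Y'=\psi(Y)$. The
pair $(\psi_x,\psi)$ is an isomorphism of symplectic groupoids
$L\ltimes Y\to L'\ltimes Y'$. Indeed, translation by an invariant
element of $\fl^*$ changes $\SP{y,l^{-1}\dd l}$ by a closed form.
Composing it with the equivalences given by restriction to $Y$ and
$Y'$, we obtain the Morita equivalence
$$
P_\psi=(K'\times Y\times K)/L,\qquad
l(k',y,k)=(k'\psi_x(l)^{-1},\,l\cdot y,\,lk).
$$
Its symplectic form is induced by
\begin{equation}\label{eq:model}
\dd\SP{\psi(y),k'^{-1}\dd k'}+\dd\SP{y,\dd k\,k^{-1}},
\end{equation}
and it has the tautological frame $y\mapsto[1,y,1]$.

\begin{lemma}\label{lem:frames}
Let $P$ be a $(K',K)$-space.
\begin{enumerate}
\item[$(i)$] A frame $p$, extended to a small slice, determines a
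unique isomorphism of $P_\psi$ onto an open subspace of $P$ taking the
tautological frame to $p$.
\item[$(ii)$] Every orbit of $K'\times K$ in $P$ contains a value of a
frame.
\item[$(iii)$] The germs of frames through a given orbit, lying over
$x\in\ft^*_+$, form a $\cZ_x$-torsor under $(p\zeta)(y)=p(y)\zeta(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(i)$, the only candidate is $[k',y,k]\mapsto k'p(y)k$. It is well
defined by \eqref{eq:frame}, and by \eqref{eq:pull} it pulls $\Omega$
back to \eqref{eq:model}. Since the dimensions agree, it is a local
symplectomorphism. If $k'p(y)k=p(y_1)$, then $k^{-1}\cdot y=y_1$, so
$k\in L$ by (S1). Using the $L$-action we may take $k=1$. Then $y=y_1$
and $k'=1$, which proves injectivity.

For $(ii)$, choose $p_0$ in the orbit so that $x=\sour(p_0)$ and
$x'=\tar(p_0)$ lie in the chambers. Let $L$ and $L'$ be their
stabilizers, and let $Y$ and $Y'$ be slices. By (S3),
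$$
Q=\sour^{-1}(Y)\cap\tar^{-1}(Y')
$$
is a Hamiltonian $L'\times L$-manifold of dimension $\dim L+\dim L'$.
The moment map is constant on $L'p_0L$, so this orbit is isotropic. It
is connected and contains the free orbits $L'p_0$ and $p_0L$. Counting
dimensions, we find that the three orbits coincide and are Lagrangian.
There is thus an isomorphism $\chi:L\to L'$ with $p_0l=\chi(l)p_0$.
Replacing $p_0$ by $l'p_0$ conjugates $\chi$ by $l'$, so we may assume
that $\chi$ preserves the pinnings. Then
$\psi(y)=x'+\chi_*(y-x)$ is a root map near $x$, with $\psi_x=\chi$.

The corresponding cross-section of $P_\psi$ has a Lagrangian orbit
through $[1,x,1]$ with the same stabilizer as $p_0$. By the
equivariant Lagrangian neighbourhood theorem, neighbourhoods of the
two orbits are equivariantly symplectomorphic, by a map taking
$[1,x,1]$ to $p_0$. The moment maps agree on the orbits, hence on
connected neighbourhoods. The image of the tautological frame is a
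frame through $p_0$.

For $(iii)$, let $p_1$ and $p_2$ be frames through the same orbit.
Their values at $x$ have the same images under $\sour$ and $\tar$, so
$p_2(x)=p_1(x)l$ with $l\in L$, by the preceding argument. The two
pinned isomorphisms $L\to L'$ differ by conjugation by $l$. They are
therefore equal, and the frames have the same root map. By $(i)$, the
group $K$ acts freely and transitively on the $\tar$-fibres of an
invariant neighbourhood of the orbit. Hence $p_2=p_1\zeta$ for a
unique smooth germ $\zeta:Y\to K$. Applying $\sour$ gives
$\zeta(y)\cdot y=y$, so $\zeta$ takes values in $L$. By
\eqref{eq:pull}, the last two conditions in \eqref{eq:frame} hold for
$p_1\zeta$ exactly when $\zeta$ satisfies the conditions of
Lemma~\ref{lem:central}.
\end{proof}

\subsection{Equivalences as torsors}

By Lemma~\ref{lem:frames}, a Morita equivalence $P$ between
$\cK'_{O'}$ and $\cK_O$ induces a bijective root map $\psi:O\to O'$,
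and its frames form a $\cZ$-torsor $\Fr(P)$ on $O$.

\begin{proposition}\label{prop:torsor}
Fix a bijective root map $\psi:O\to O'$. The functor $\Fr$ is an
equivalence from the category of Morita equivalences inducing $\psi$
to the category of $\cZ$-torsors on $O$. There are natural,
associative isomorphisms
$$
\psi^*\Fr(P')\wedge^{\cZ}\Fr(P)\cong\Fr(P'\otimes P).
$$
\end{proposition}

\begin{proof}
Objects and morphisms of both categories can be glued over open covers
of $O$. By Lemma~\ref{lem:frames}$(i)$, given frames of two
equivalences over the same open set, exactly one isomorphism over that
set takes one frame to the other. So $\Fr$ is fully faithful. Every
torsor is locally trivial, hence locally of the form $\Fr(P_\psi)$,
and gluing shows that $\Fr$ is essentially surjective.

If $p$ and $p'$ are frames of $P$ and $P'$, then
$y\mapsto[p'(\psi(y)),p(y)]$ is a frame of $P'\otimes P$. This product
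is associative. It is balanced over $\cZ$, because \eqref{eq:frame}
and $\zeta(y)\cdot y=y$ give
\begin{equation}\label{eq:conj}
p(y)\zeta(y)=\psi_x(\zeta(y))\,p(y).
\end{equation}
It therefore defines a map of torsors, which is an isomorphism.
\end{proof}

\section{Proper groupoids and their invariants}\label{sec:class}

\subsection{Groupoids and gerbes}

Let $C=\bigsqcup C_i$ be as above, and consider the symplectic
groupoid $\cK=\bigsqcup K_i\ltimes V_i$, where $V_i=K_i\cdot C_i$. A
symplectic groupoid over $V=\bigsqcup V_i$ is \textbf{adapted} to $C$
if it contains $\cK$ as an open symplectic subgroupoid. By
Theorem~\ref{thm:zung}, every proper twisted presymplectic groupoid is
Morita equivalent to an adapted one: take for the $K_i$ the identity
components of the isotropy groups at the centres of the balls, with
any pinnings.

An \textbf{extension of $\cE$ by $\cZ$} is an \'etale topological
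groupoid $\cF$ over $C$, with a surjective \'etale morphism
$\cF\to\cE$ whose kernel is identified with $\cZ$, such that
conjugation induces the given action of $\cE$ on $\cZ$.

\begin{proposition}\label{prop:ext}
The category of proper symplectic groupoids adapted to $C$, with
isomorphisms fixing $\cK$, is equivalent to the category of pairs
$(\cE,\cF)$, where $\cE$ presents a root orbifold over $C$ and $\cF$
is an extension of $\cE$ by $\cZ$. The equivalence commutes with
restriction to open subsets of $C$.
\end{proposition}

\begin{proof}
Let $\Grd$ be adapted. Its arrows from $V_i$ to $V_j$ form a
$(K_j,K_i)$-space under left and right multiplication by $\cK$. Put
$$
\cE=\cK\backslash\Grd/\cK.
$$
By Lemma~\ref{lem:frames}, $\cE$ is covered by open sets $E$ that
$\sour$ and $\tar$ map homeomorphically onto open subsets of $C$. For
each of them, $\tar\circ\sour^{-1}$ is a root map, and the preimage
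$\Grd_E\subset\Grd$ is a Morita equivalence inducing it.

The isotropy groups of $\cK$ are open and connected, so they are the
identity components of those of $\Grd$. They are thus preserved by
conjugation, and multiplication descends to $\cE$. Since $\omega$ is
multiplicative, products and inverses of frames are frames. Hence
$\cE$ is an \'etale groupoid, and the germs of frames form an \'etale
groupoid $\cF$ over $C$. By Lemma~\ref{lem:frames}$(iii)$ and
\eqref{eq:conj}, $\cF$ is an extension of $\cE$ by $\cZ$.

Conversely, suppose that $(\cE,\cF)$ is given. For each open bisection
$E\subset\cE$, Proposition~\ref{prop:torsor} gives an equivalence
$\Grd_E$ with $\Fr(\Grd_E)=\cF|_E$, unique up to unique isomorphism.
By uniqueness, these glue to a symplectic manifold $\Grd$ lying over
$\cE$. The multiplication of $\cF$ gives isomorphisms
\begin{equation}\label{eq:mult}
\Grd_E\otimes\Grd_{E'}\rmap\Grd_{EE'}.
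\end{equation}
They are associative and compatible with restrictions, because $\Fr$
is faithful. The unit section of $\cF$ identifies the part of $\Grd$
over the units of $\cE$ with $\cK$. An arrow $k'p(y)k$ has the inverse
$k^{-1}p^{-1}(\psi(y))k'^{-1}$, where $p^{-1}$ is the inverse of $p$
in $\cF$. Thus $\Grd$ is a Lie groupoid, and its form is
multiplicative because the maps \eqref{eq:mult} are symplectic.

Proposition~\ref{prop:torsor} shows that the two constructions are
mutually inverse, on objects and on isomorphisms. Finally,
$\Grd\to\cE$ and $V\to C$ are, piecewise, quotient maps for compact
groups, and each $\Grd_E$ is Hausdorff. So $\Grd$ is Hausdorff and
proper exactly when $\cE$ is.
\end{proof}

We recall the classification of abelian gerbes
\cite[IV.3.4]{giraud}; see also \cite{moerdijk}. An extension $\cF$
presents a gerbe on $\fB$ banded by $\cZ$, and every such gerbe arises
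in this way after $\cE$ is pulled back to an open cover of $C$. Gerbes
are classified by $H^2(\fB,\cZ)$, and the self-equivalences of a gerbe
by $H^1(\fB,\cZ)$.

We call the class $c$ of $\cF$ the \textbf{Dixmier--Douady class} of
$\Grd$. Without walls, frames are just Lagrangian sections, and $c$ is
the class of \cite{CFM2}. Let $\Aut(\fB,c)$ be the group of
isomorphism classes of automorphisms of $\fB$ that fix $c$.

\begin{theorem}\label{thm:main}
Every proper twisted presymplectic groupoid $\Grd$ determines a root
orbifold $\fB$ and a class $c\in H^2(\fB,\cZ)$, with the following
properties.
\begin{enumerate}
\item Every pair $(\fB,c)$ occurs.
\item Two groupoids are Morita equivalent if and only if their pairs
are isomorphic, and every isomorphism of pairs is induced by a Morita
equivalence.
\item There is an exact sequence
$$
H^1(\fB,\cZ)\rmap\Pic(\Grd)\rmap\Aut(\fB,c)\rmap1,
$$
whose first map is injective if $\fB$ is effective.
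\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Grd_1$ and $\Grd_2$ be adapted to $C^1$ and $C^2$, with pairs
$(\cE_1,\cF_1)$ and $(\cE_2,\cF_2)$. The linking groupoid of an
equivalence between them is proper and adapted to $C^1\sqcup C^2$. By
(M2) and Proposition~\ref{prop:ext}, Morita equivalences correspond to
pairs $(\cE,\cF)$ over $C^1\sqcup C^2$ that restrict to the given
pairs, and in which every orbit meets both pieces. Such a pair is the
same as an isomorphism $\fB_1\to\fB_2$ together with an equivalence of
gerbes covering it. This correspondence respects isomorphisms between
equivalences. It also respects composition, by
Proposition~\ref{prop:torsor}.

In particular, the pair $(\fB,c)$ does not depend on the adapted
groupoid chosen to represent $\Grd$. Part (2) follows, since gerbes
are equivalent exactly when their classes agree. For (1), present a
gerbe with class $c$ by an extension over a countable cover and apply
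Proposition~\ref{prop:ext}.

For (3), the kernel of $\Pic(\Grd)\to\Aut(\fB,c)$ consists of the
classes of self-equivalences of the gerbe that cover the identity. Two
distinct elements of $H^1(\fB,\cZ)$ can become isomorphic only through
a nontrivial automorphism of the identity of $\fB$. There is no such
automorphism when $\fB$ is effective.
\end{proof}

Every root orbifold thus has a distinguished \textbf{split groupoid},
given by $\cF=\cE\ltimes\cZ$. The class $c$ is the obstruction to an
equivalence with it.

\subsection{The cohomology of $\cZ$}

Let $\cA$ be the local system of affine functions whose differentials
lie in $\Lambda$. Let $\partial\fB$ be the orbifold of pairs
$(x,\alpha)$, where $\alpha$ is a simple root of $L_x$, and let
$i:\partial\fB\to\fB$ be the projection. The rule
$f\mapsto\alpha(\dd f)$ defines a map of sheaves $\cA\to i_*\Z$.

\begin{proposition}\label{prop:coh}
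For $k\geq1$, there is an exact sequence
$$
H^k(\fB,\cA)\to H^k(\partial\fB,\Z)\to H^k(\fB,\cZ)\to
H^{k+1}(\fB,\cA)\to H^{k+1}(\partial\fB,\Z).
$$
\end{proposition}

\begin{proof}
Let $\cO$ be the sheaf of functions that, near each $x$, extend to
smooth $W_x$-invariant functions. Let $\cO'$ be the sheaf of functions
locally of the form $f+\SP{\cdot,v}$, where $f\in\cO$ and
$\alpha(v)\in\Z$ for all simple roots $\alpha$ of $L_x$. The
exponentials of these vectors $v$ make up $Z(L_x)$. We obtain exact
sequences
$$
0\to\cA\to\cO'\xrightarrow{\ \exp\circ\,\dd\ }\cZ\to0,\qquad
0\to\cO\to\cO'\to i_*\Z\to0.
$$
The last map sends a function to its derivative in the direction
$\alpha$ along the wall of $\alpha$. It is onto because the simple
roots of $L_x$ are independent. Its kernel is $\cO$ because a vector
killed by all of them is $W_x$-invariant.

The sheaf $\cO$ has partitions of unity and $\cE$ is proper, so
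averaging with a cut-off function shows that $\cO$ is acyclic. The map
$i$ is finite. Hence $H^k(\fB,\cO')=H^k(\partial\fB,\Z)$ for $k\geq1$,
and the first sequence gives the result.
\end{proof}

\begin{corollary}\label{cor:convex}
Suppose that $\fB$ is a contractible manifold with corners whose walls
are contractible. Then there is exactly one Morita class with root
orbifold $\fB$, and its Picard group is $\Aut(\fB)$.
\end{corollary}

\begin{example}
For $K$ compact, connected and semisimple, the root orbifold of
$K\ltimes\fk^*$ is $\ft^*_+$. Its Picard group is therefore
$\mathrm{Out}(K)$. For simply connected $K$, this is the conjecture of
\cite{BW}, proved in \cite{BF}.

If $K$ is simple and simply connected, the root orbifold of the
conjugation groupoid is the alcove, labelled by the affine simple
roots. Its Picard group is the automorphism group of the affine Dynkin
diagram.
\end{example}

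\begin{example}
Let $K=T^2\times SU(2)$, and let $\fB$ be the quotient of the chamber
$\R^2\times[0,\infty)$ by the translations in $\Z^2$. Both $\fB$ and
$\partial\fB$ are homotopy equivalent to a 2-torus, so
$H^3(\fB,\cA)=0$. The image of $H^2(\fB,\cA)$ in
$H^2(\partial\fB,\Z)=\Z$ is $\alpha(\Lambda)=2\Z$. Thus
$H^2(\fB,\cZ)=\Z/2$, while the corresponding group for the interior of
$\fB$ vanishes. We get two inequivalent groupoids whose regular parts
are equivalent, so $c$ is not determined by the class of \cite{CFM2}
on the regular part.
\end{example}

\subsection{Multiplicity-free spaces}

Let $\Grd$ be adapted, and let $\Grd^0$ be the split groupoid with the
same $\cE$. Let $S^0$ be a Hamiltonian $\Grd^0$-space that is
\textit{multiplicity free}, in the sense that $S^0/\cK\to C$ is a
homeomorphism. Denote by $\cL$ the sheaf on $\fB$ of local
automorphisms of $S^0$ as a Hamiltonian $\cK$-space. It is abelian,
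because over the interior of the chamber each fibre of $\mu$ is a
single torus orbit (cf.\ \cite{knop}). Acting by central bisections
gives a map $\cZ\to\cL$.

\begin{proposition}
There is a Hamiltonian $\Grd$-space that, as a $\cK$-space, is locally
over $C$ isomorphic to $S^0$ if and only if the image of $c$ in
$H^2(\fB,\cL)$ vanishes. The isomorphism classes of such spaces then
form a torsor under $H^1(\fB,\cL)$.
\end{proposition}

\begin{proof}
The $\cK$-spaces $S$ locally isomorphic to $S^0$ correspond to
$\cL$-torsors on $C$, through the sheaf $Q$ of local isomorphisms
$S^0\to S$. Extending the action to $\Grd$ means choosing associative
isomorphisms $\Grd_E\otimes S\to S$, compatible with restrictions.
Since $\Grd^0_E\otimes S^0\cong S^0$, Proposition~\ref{prop:torsor}
shows that the torsor of $\Grd_E\otimes S$ is
$\cF|_E\wedge^{\cZ}E_*Q$. These data are therefore exactly the
trivializations of the gerbe obtained from $\cF$ along $\cZ\to\cL$.
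\end{proof}

Without walls, one may take $S^0=T^*C/\Lambda$. Then $\cL=\cZ$, and we
find the obstruction to isotropic realizations of \cite{CFM2}. We do
not address which root orbifolds admit a space $S^0$.

\section{Poisson manifolds in a Morita class}\label{sec:poisson}

In this section, $(\Grd,\omega)$ is a symplectic groupoid over $U$,
not necessarily proper. A \textbf{model} is a principal Hamiltonian
$\Grd$-space $S$ such that $\mu$ is onto and $S/\Grd$ has pure
dimension. We write $S_u=\mu^{-1}(u)$. In view of (M1), we want a
model whose fibres $S_u$ are connected and simply connected.

\subsection{Attaching handles}

Call $B\in\wedge^2(T_uU\oplus\R^q)^*$ \textbf{admissible} if
$\omega+(T\sour\times\id)^*B$ is nondegenerate on
$T_{1_u}\Grd\oplus\R^q$. Let $V\subset U$ and $D\subset\R^q$ be open,
and let $B$ be a closed 2-form on $V\times D$, admissible at every
point. Then
\begin{equation}\label{eq:handle}
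\bigl(\sour^{-1}(V)\times D,\;\omega+(\sour\times\id)^*B\bigr),
\qquad\mu=\tar,
\end{equation}
is a principal Hamiltonian space with quotient $V\times D$.
Nondegeneracy away from the units follows by translating with local
Lagrangian bisections.

\begin{lemma}\label{lem:admissible}
Let $q\geq1$, and let $N\subset T_uU$ be the tangent space to the
orbit. If the open set of admissible elements is nonempty, then it has
two components, both simply connected. They correspond to the
orientations of $N\oplus\R^q$.
\end{lemma}

\begin{proof}
Put $\Omega=\omega+(T\sour\times\id)^*B$ and $F=\ker T\sour$. For
every $B$, we have $F\cap\ker\Omega=0$, and the orthogonal of $F$ is
$F^\Omega=\ker T\tar\oplus\R^q$. The kernel of $\Omega|_{F^\Omega}$ is
thus $(F\cap F^\Omega)\oplus\ker\Omega$. So $B$ is admissible exactly
when the form induced on $F^\Omega/(F\cap F^\Omega)=N\oplus\R^q$ is
symplectic. That form is the restriction of $B$ plus a fixed form.
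The admissible set is therefore homotopy equivalent to the space of
symplectic forms on $N\oplus\R^q\cong\R^{2a}$, hence to $O(2a)/U(a)$.
Each component $SO(2a)/U(a)$ is simply connected.
\end{proof}

Fix a model $S$ with quotient $M$, and fix $k\in\{1,2\}$. Choose a
symplectic vector space $Z=\R^{2m}$, with $m$ larger than
$1+\dim U$, and let $r$ be its first coordinate. Then $S\times Z$ is a
model; we denote its form by $\Omega$. Put
$$
D_\epsilon=\{w\in\R^k:|w|<1+\epsilon\},\qquad
A_\epsilon=\{w\in D_\epsilon:|w|>1-\epsilon\}.
$$

\begin{lemma}\label{lem:handle}
Let $\ell:\mathbb{S}^{k-1}\to S_u$ be smooth. There exist a ball
$V\subset U$ around $u$, a ball $D'\subset\R^d$ around $0$, a number
$\epsilon>0$, and a smooth map
$$
\lambda:V\times A_\epsilon\times D'\rmap S\times Z
$$
with the following properties.
\begin{enumerate}
\item[$(i)$] We have $\mu(\lambda(v,w,n))=v$ and
$r(\lambda(v,w,n))=1-|w|$.
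\item[$(ii)$] The $Z$-component of $\lambda$ lies in the unit ball,
and its $S$-component on $\{u\}\times\mathbb{S}^{k-1}\times\{0\}$ is
$\ell$.
\item[$(iii)$] The induced map into $M\times Z$ is an open embedding.
\item[$(iv)$] On $H=V\times D_\epsilon\times D'$ there is a closed
admissible 2-form $B$ that equals $\lambda^*\Omega$ where $|w|>1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\mu$ is a submersion, $\ell$ extends to a map
$\lambda_0:V\times\mathbb{S}^{k-1}\to S$ over a small ball $V$. Choose
an embedding $j$ of $V\times\mathbb{S}^{k-1}$ into a small
neighbourhood of $0$ in $\{r=0\}\subset Z$. For
$w=|w|\theta\in A_\epsilon$, set
$$
\lambda_1(v,w)=\bigl(\lambda_0(v,\theta),\;
j(v,\theta)+(1-|w|)e_1\bigr).
$$
This map induces an embedding into $M\times Z$. Let $\nu$ be its
normal bundle along $\{u\}\times\mathbb{S}^{k-1}$, and let $d\geq1$ be
the rank of $\nu$. Along that sphere,
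$$
T(S\times Z)\cong T\bigl(\sour^{-1}(V)\times A_\epsilon\bigr)\oplus\nu.
$$
The left side is symplectic and the first summand is trivial. So $\nu$
is orientable, and hence trivial.

The map $(\mu,r)\circ\lambda_1$ is a submersion. A trivialization of
$\nu$ can therefore be represented by vectors tangent to the fibres of
$(\mu,r)$. Extend these vectors along $\lambda_1$, exponentiate them
inside those fibres, and shrink the domains. This gives $\lambda$
satisfying $(i)$--$(iii)$.

By \eqref{eq:ham} and $(iii)$, the form $\lambda^*\Omega$ is
admissible. On $\{u\}\times A_\epsilon\times\{0\}$, it defines a map
into the set described in Lemma~\ref{lem:admissible}. If $k=1$,
reverse one normal vector at one of the two ends, if necessary, so
that both ends land in the same component. In either case, that lemma
lets us extend the map over the core
$\{u\}\times D_\epsilon\times\{0\}$. We obtain a 2-form $\tilde B$ on
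$H$, possibly not closed, that is admissible along the core and equals
$\lambda^*\Omega$ on a neighbourhood of $\{|w|\geq1\}$.

Let $\iota$ be the inclusion of the core and $\pi$ the projection onto
it. Let $h$ be the homotopy operator for the radial contraction of
$V\times D'$ to $(u,0)$. Define
$$
B=\tilde B-h\,\dd\tilde B=\pi^*\iota^*\tilde B+\dd h\tilde B.
$$
The core has dimension at most $2$, so $\iota^*\tilde B$ is closed,
and so is $B$. The form $h\,\dd\tilde B$ vanishes where $|w|>1$,
because the contraction preserves $w$. It also vanishes at the points
of the core, which the contraction fixes. Hence $B$ is admissible
along the core, and on all of $H$ after shrinking $\epsilon$, $V$ and
$D'$.
\end{proof}

\begin{proposition}\label{prop:kill}
There is a model $S'$, with an inclusion $S\subset S'$ over $U$, such
that for every $u$ the pair $(S'_u,S_u)$ is $(k-1)$-connected and
every map $\mathbb{S}^{k-1}\to S_u$ is null-homotopic in $S'_u$.
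\end{proposition}

\begin{proof}
Let $X$ be the space of continuous maps $\mathbb{S}^{k-1}\to S$ with
image in a single fibre of $\mu$. It is second countable in the
compact-open topology. Each application of Lemma~\ref{lem:handle}
determines a subset of $X$: the maps into a fibre $S_v$, $v\in V$,
that are homotopic in $S_v$ to $\lambda_0(v,\cdot)$. These subsets are
open, since nearby maps into one fibre can be joined by fibrewise
geodesics, and they cover $X$. Choose a countable subcover, with data
$(V_\beta,\lambda_\beta,H_\beta,B_\beta)$. By $(ii)$, after
translations in $\{r=0\}\subset Z$, the images of the $\lambda_\beta$
in $M\times Z$ are disjoint.

Let $S_\beta$ be the space \eqref{eq:handle} over $H_\beta$. By
\eqref{eq:ham}, the map
$$
(g,w,n)\mapsto g\,\lambda_\beta(\sour(g),w,n)
$$
is an isomorphism of Hamiltonian spaces from the part of $S_\beta$
where $|w|>1$ onto an open subspace of $S\times\{r<0\}$. Use these
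maps to glue all the $S_\beta$ to $S\times\{r<0\}$, and call the
result $S'$. It is a principal bundle over
$$
M'=\bigl(M\times\{r<0\}\bigr)\cup\bigcup_\beta H_\beta.
$$
The function $r$ extends continuously to $M'$, as $1-|w|$ on each
$H_\beta$, and separates the added points from the old ones. Added
points in different handles are separated by the disjoint open sets
$H_\beta$. So $M'$ is Hausdorff, and $S'$ is a model. We include $S$
as $S\times\{-e_1\}$.

Put $F_\beta=\tar^{-1}(u)\cap\sour^{-1}(V_\beta)$. Up to homotopy,
$S'_u$ is obtained from $S_u$ by attaching the spaces
$F_\beta\times\mathbb{D}^k$ along $F_\beta\times\mathbb{S}^{k-1}$,
where $\mathbb{D}^k$ is the closed disc. The pair is therefore
$(k-1)$-connected. Any map $\mathbb{S}^{k-1}\to S_u$ is homotopic to
the attaching map of a disc $\{1_u\}\times\mathbb{D}^k$, for some
$\beta$ with $u\in V_\beta$.
\end{proof}

\begin{theorem}\label{thm:poisson}
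Every twisted presymplectic groupoid is Morita equivalent to the
$\sour$-simply-connected symplectic groupoid $\Sigma(M)$ of a
connected Poisson manifold.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:slices}, we may take $\Grd$ symplectic over a union
of balls $U_i$, with dimensions that are bounded and of the same
parity. For suitable $n_i$, the space
$\bigsqcup_i\sour^{-1}(U_i)\times\R^{2n_i}$ is a model. Applying
Proposition~\ref{prop:kill} with $k=1$ gives a model with connected
fibres. Applying it again with $k=2$ gives a model $S$ whose fibres
are also simply connected. By (M1), the groupoid $(S\times_US)/\Grd$
is $\Sigma(M)$ for $M=S/\Grd$, and it is Morita equivalent to $\Grd$.
Its orbits and its orbit space are connected, so $M$ is connected.
\end{proof}

\subsection{Applications to Poisson manifolds}

Two integrable Poisson manifolds are Morita equivalent exactly when
their $\sour$-simply-connected symplectic groupoids are \cite{xu91}.
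Theorems~\ref{thm:main} and~\ref{thm:poisson} now combine as follows.

\begin{corollary}\label{cor:poisson}
Morita equivalence classes of connected Poisson manifolds of strong
proper type are in bijection with isomorphism classes of pairs
$(\fB,c)$, where $\fB$ is a connected root orbifold and
$c\in H^2(\fB,\cZ)$.
\end{corollary}

In \cite{CFM3}, the leaf space $B$ of a Poisson manifold of proper
type is given a classical orbifold structure, in which the walls are
mirrors. Its \textit{Weyl group} is the kernel of the map
$\pi_1^{\mathrm{orb}}(B)\to\pi_1^{\mathrm{orb}}(B^{\mathrm{reg}})$,
where $B^{\mathrm{reg}}$ is the leaf space of the regular part. It is
shown there to be a Coxeter group.

\begin{corollary}
Every finitely generated Coxeter group whose exponents $m_{ij}$,
$i\neq j$, lie in $\{2,3,4,6,\infty\}$ is the Weyl group of a Poisson
manifold of strong proper type.
\end{corollary}

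\begin{proof}
Choose a generalized Cartan matrix $(a_{ij})_{i,j\in I}$ with
$a_{ij}a_{ji}=0,1,2,3,4$ according as $m_{ij}=2,3,4,6,\infty$. Let
$\Lambda$ be the lattice with basis $(\alpha_i^\vee)$, and define
$\alpha_j\in\Lambda^*$ by $\alpha_j(\alpha_i^\vee)=a_{ij}$. Let $\fB$
be the set of $x\in\Lambda^*\otimes\R$ such that all
$\SP{x,\alpha_i^\vee}\geq0$ and the subset
$$
J(x)=\{i\in I:\SP{x,\alpha_i^\vee}=0\}
$$
is of finite type. Near $x$, it is an open subset of the chamber of
the compact group with lattice $\Lambda$ and simple roots
$(\alpha_j)_{j\in J(x)}$. So $\fB$ is a root orbifold.

By Corollary~\ref{cor:poisson}, it comes from a Poisson manifold of
strong proper type. Both $\fB$ and its walls are convex, so this
manifold is unique up to Morita equivalence, by
Corollary~\ref{cor:convex}. Two walls meet exactly when
$m_{ij}<\infty$, and the local dihedral group then has order
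$2m_{ij}$. Hence $\pi_1^{\mathrm{orb}}(B)$ is the given Coxeter group
\cite{davis}. The regular part is an open orthant, so the Weyl group
is all of $\pi_1^{\mathrm{orb}}(B)$.
\end{proof}

\end{document}
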